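# Del Pezzo surfaces over Dedekind schemes with perfect residue fields

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Lattices and generic anticanonical curves
3. Integral models of Del Pezzo surfaces of degree $d\ge 3$
4. The exceptional models
5. Del Pezzo surfaces of degree 2

References

## 1. Introduction

### a. Discussion of the problem

Let $S$ be a Dedekind scheme with function field $K$, and let $X_K$ be a smooth Del Pezzo surface of degree $d$. One wants to extend $X_K$ over $S$, without enlarging $K$, to a terminal threefold with integral fibres and an ample anticanonical class of small index. Corti [Co, 1.10, 1.15] did this for $d\ge2$ when $S$ is a complex curve. For cubic surfaces over a general discrete valuation ring he found an obstruction, the *exceptional model*, and conjectured that there is no other. In [Co, 1.23] he asked for an extension to the other degrees and to residue characteristics 2 and 3.

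Kollár [Ko1] settled the cubic case by means of semistable equations. For curves over an algebraically closed field, Abban, Fedorchuk and Krylov [AFK] treat $d=1$ in characteristic $\ne2,3$ and $d=2$ in characteristic $\neq 2$. Kitagawa [Ki] treats $d=4$ in characteristic $\ne2$.

For residue fields that are not closed, there are constructions in particular degrees. These include Artin's models of Severi–Brauer surfaces [Ar], the models of Kresch and Tschinkel for certain tame degenerations in degree 6 [KT], and Loginov's canonical Gorenstein models in degree 1 [Lo]. Semistable quartic models, including those whose fibre consists of four planes, are studied in [Ti] and [CV].

We answer Corti's question for Del Pezzo surfaces of every degree $d\ge2$ when the residue fields are perfect, in every characteristic. This covers rings of integers of number fields, curves over finite fields, and all excellent Dedekind schemes over $\mathbb Q$.

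### b. Statement and discussion of the results

**1.1 Basic setup.** $S$ is an excellent Dedekind scheme whose closed points have perfect residue fields. A *model* of $X_K$ is a normal scheme, flat and proper over $S$, with generic fibre $X_K$. When $S=\operatorname{Spec}\mathcal O$ is local, $t$ is a parameter, $k$ is the residue field, and the subscript $0$ denotes reduction modulo $t$.

**1.2 Definition.** Let $d\ge3$. A model $U$ is *anticanonical* if it is Gorenstein and $-K_U$ is relatively very ample. We then regard it as embedded by $-K_U$. It is *standard* if, in addition, it is terminal and its fibres are integral. The fibres need not be geometrically integral.

**1.3 Definition.** Let $S$ be local. An anticanonical model $U$ with cDV singularities (2.4) is *exceptional* if, over the strict henselization, it has one of the following forms. Orbits refer to the Galois group of $k$.

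* **(E3)** $d=3$ and $U_0=(xyz=0)$. The planes form one orbit, and $U$ is singular along the three double lines.
* **(E4a)** $d=4$ and $U=(xy-tP=zw-tQ=0)$ has isolated singularities. The four planes of $U_0$ form two orbits, each a pair of planes meeting in a point.
* **(E4b)** $d=4$ and $U=(q_i(x,y,z)+tP_i=0,\ i=1,2)$. The fibre is one orbit of four distinct planes through the line $\ell=(x=y=z=0)$. The quadrics $P_1,P_2$ have no common zero on $\ell$.
* **(E6)** $d=6$, $U$ has isolated singularities, and $U_0=2\Pi+Z_1+\dots+Z_4$ is a sum of planes. The $Z_i$ form one orbit, span $\mathbb P^6$, and meet $\Pi$ in four lines in general position.

Type (E3) is Corti's.

**1.4 Theorem.** *Let $S$ be local and $d\ge3$.*

*1.4.1 $X_K$ has a standard model or an exceptional model.*

*1.4.2 It never has both, and an exceptional model is unique.*

*1.4.3 Types (E3), (E4a), (E4b), (E6) occur over $\mathcal O$ exactly when $k$ has an extension of degree $3,2,4,4$ respectively. For the occurrence of (E6) we assume $\operatorname{char}K\neq2$.*

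**1.5 Corollary.** *If $d\in\{5,7,8,9\}$, then $X_K$ has a standard model over $S$. For $d=3,4,6$ this fails over every $\mathbb Z_p$.*

The next result applies whether or not a standard model exists.

**1.6 Theorem.** *Let $d\ge2$. Then $X_K$ has a terminal model $X$ over $S$, with irreducible fibres and $-K_X$ relatively ample, satisfying the following bounds.*

| $d$ | 2 | 3 | 4 | 6 | 5, 7, 8, 9 |
|---|---|---|---|---|---|
| index of $K_X$ divides | 6 | 2 | 2 | 2 | 1 |
| multiplicity of a fibre is at most | 2 | 1 | 2 | 1 | 1 |

*For $d=2$ and $d=4$ there are surfaces over $\mathbb Q_p$ with no terminal model, of any index, having ample $-K$ and an integral special fibre.*

If $\rho(X_K)=1$, then $X\to S$ is a Mori fibre space.

**1.7 Remark.** No novelty is claimed for 1.4.1 when $d=3$. Our method follows Kollár in replacing a termination argument by an extremal choice. It follows Corti in using minimal models of anticanonical curves. The model of index 2 that we attach to (E6) should be compared with Type I of [KT].

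### c. Open questions

**1.8** We do not treat imperfect residue fields or $d=1$. Which exceptional models occur when the residue field is imperfect?

**1.9** We do not prove that the index 6 in degree 2 is optimal.

### d. Structure of the paper

In §2 we relate lattices in $H^0(X_K,-K)$ to models of curves of genus one. In §3 we choose a maximal lattice and prove 1.4.1. In §4 we prove the rest of 1.4, and 1.6 for $d\geq3$. Degree 2 is treated in §5.

## 2. Lattices and generic anticanonical curves

This section reduces the theorems to an equivariant local problem and collects the tools for solving it.

**2.1 Notation.** From now on $\mathcal O$ is complete, $k$ is algebraically closed, and $d\geq2$. A *valuation* is the valuation of $K(X_K)$ defined by a component of the special fibre of some model. We identify components with their valuations and put $e(v)=v(t)$. A group $G$ acts compatibly on $\mathcal O$ and $X_K$, with finite orbits on valuations. A scheme is *$G$-irreducible* if its components form one orbit.

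This setting suffices. The surface has good reduction at almost all points of $S$, and models can be glued at the others. At such a point we pass to the completed strict henselization and let $G$ be the Galois group. Every valuation is extracted by blowing up an ideal containing a power of $t$. It is therefore defined over a finite unramified extension, and its discrepancy is unchanged by this passage. Our models are given by $G$-stable lattices, and these descend.

**2.2 Algebras and models.** Put $R=\bigoplus R_m=\bigoplus H^0(X_K,-mK)$. If $v$ is a component of a model $Y$ and $s\in R_m$, let $v(s)$ be the order of $s$ as a rational section of $\omega_{Y/\mathcal O}^{-m}$. This does not depend on $Y$. For a finite nonempty set $\Sigma$ of valuations put
$$R_m^\Sigma=\{s\in R_m: v(s)\ge0\text{ for all }v\in\Sigma\}.$$
This is a lattice, because it contains no line and $\mathcal O$ is complete.

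Let $A\subset R$ be a finitely generated graded $\mathcal O$-algebra, with $R$ finite over $A\otimes K$. Let $U(A)$ be the normalization of $\operatorname{Proj}A$ in $K(X_K)$. Let $v(A)$ be the minimum of $v(s)/\deg s$ over homogeneous generators. For a lattice $\Lambda\subset R_1$, the symbols $U(\Lambda)$ and $v(\Lambda)$ refer to $A=\mathcal O[\Lambda]$.

Suppose that $v(A)=0$ on the set $\Sigma$ of components of $U(A)_0$. Comparing sheaves in codimension one gives $\mathcal O(m)=\mathcal O(-mK)$ whenever $A_m$ has no base point. Hence
$$a(v,U(A))=-v(A)\quad\text{for all }v. \tag{2.2.1}$$
Moreover $U(A)=\operatorname{Proj}R^\Sigma$, so $G$ acts on it if $\Sigma$ is $G$-stable. We call $v$ *crepant* if its discrepancy is zero, and this includes the components.

Call a presentation of $A$ as a weighted complete intersection *balanced* if its Poincaré residue gives, up to a unit, the tautological identification $\mathcal O(1)=\mathcal O(-K)$ on $X_K$. By adjunction we then have $v(A)\ge0$ for each component of $U(A)_0$. Equality holds exactly when $\operatorname{Proj}A$ is generically normal along that component. A presentation stays balanced when the variables and the equations are divided by powers of $t$ having the same product (compare [Co, 4.9]).

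Every model is dominated by a regular one [CP]. If $Y$ is regular, $v$ is exceptional over $Y$, and an effective divisor $D$ has multiplicity at most $\mu$ at the centre of $v$, then
$$v(D)\le\mu\, a(v,Y). \tag{2.2.2}$$
This follows by blowing up the successive centres of $v$.

**2.3 Lemma.** *Let $\Lambda_1\subset\Lambda_2\subset\cdots$ be lattices in $R_1$, and suppose that $v_i(\Lambda_i)\ge0$ for some valuations $v_i$. Then the chain is stationary.*

*Proof.* Fix a regular model $Y$ and put $M=H^0(Y,-K_Y)$. For $0\neq s\in M$ with divisor $D_s$ we have $v(s)=v(D_s)-a(v,Y)$. Choose $N$ such that $t^NM\subset\Lambda_1$ and $t^N$ lies in the base ideal of $M$. Then $a(v_i,Y)\le2Ne(v_i)$. By (2.2.2), $v_i(s)/e(v_i)$ is bounded above for each $s$. So $\bigcup\Lambda_i$ contains no line, and is a lattice. ∎

**2.4 cDV points.** A model $U$ is *cDV* at a closed point $p$ if some Cartier divisor $B\ni p$ is regular or has a rational double point (RDP) at $p$. We allow $B$ to be defined over an extension $\mathcal O[u_1,\dots,u_n]_{(t)}$. Such a point has embedding dimension at most 4 and multiplicity at most 2.

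We use inversion of adjunction for excellent threefolds, valid in every characteristic [Ko2]: if $B$ is klt at $p$, then $(U,B)$ is plt near $p$. Here $K_U+B$ is Cartier, so
$$a(v,U)\ge v(B) \tag{2.4.1}$$
for every exceptional $v$ whose centre contains $p$. In particular $U$ is canonical near $p$, and no crepant valuation has centre $p$.

We also use Lipman's list of RDPs [Li, §24]. A normal double point of a surface is an RDP, and one of a threefold is cDV, in each of two cases:

* its tangent cone is reduced (type $A$);
* its tangent cone is $w^2$, and the cubic term modulo $w$ is not a cube (type $D$).

**2.5 Lemma.** *Let $B$ be a normal proper flat curve over an excellent discrete valuation ring with residue field $k'$. Assume its generic fibre is a smooth, geometrically connected curve of genus one, with nonzero regular differential $\eta$. Let $\pi:\tilde B\to B$ be a resolution, and let $B^{\min}$ be the minimal regular model.*

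*2.5.1 If $\tilde B_0$ has a component of multiplicity one, so does $B_0^{\min}$. In that case $\operatorname{div}\eta=-n\tilde B_0+\Delta$, where $n\in\mathbb Z$ and $\Delta\ge0$ is supported exactly on the curves contracted in $B^{\min}$.*

*2.5.2 If $B$ has a section over the strict henselization, then $H^0(\mathcal O_{B_0})=k'$, and $B$ has at most one nonrational singularity. Such a point has residue field $k'$, and it is the centre on $B$ of every component of $B^{\min}_0$.*

*Proof.* A $(-1)$-curve of multiplicity one meets exactly one other component, and that component has multiplicity one. On $B^{\min}$ the divisor of $\eta$ is vertical and nef, hence a rational multiple of the fibre. The multiple is an integer because some component is reduced. This proves 2.5.1.

In 2.5.2, both $B$ and $\tilde B$ are cohomologically flat by Raynaud's theorem [Ra, 7.2.1]. By duality $H^1(\omega_{\tilde B})$ is torsion free, and so is its submodule $H^1(\pi_*\omega_{\tilde B})$. Hence the cyclic module $H^0(\omega_B)$ surjects onto $\omega_B/\pi_*\omega_{\tilde B}$. This sheaf is supported on the nonrational points. If it is nonzero, its support is therefore one $k'$-point. A generator of $H^0(\omega_B)$ then has poles on $\tilde B$, all over that point. By 2.5.1 it has a pole along every component of $B_0^{\min}$. ∎

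**2.6 The generic anticanonical curve.** Let $d\ge3$, and let $\Lambda\subset R_1$ be a lattice with basis $x_0,\dots,x_d$. Write $H$ for the hyperplane class and $c(v)\subset\mathbb P^d_k$ for the centre of $v$. An element $s\in\Lambda$ vanishes on $c(v)$ exactly when $v(s)>v(\Lambda)$. Enlarging $\Lambda$ without changing $v(\Lambda)$ cannot decrease $\dim c(v)$.

Put $\mathcal O'=\mathcal O[u_0,\dots,u_d]_{(t)}$, with residue field $k'$. Put $s=\sum u_ix_i$ and $\eta=\operatorname{Res}(1/s)$. For a model $Y$ dominating $U(\Lambda)$, let $B_Y\subset Y\otimes\mathcal O'$ be the member of $|H|$ defined by $s$.

The scheme $B_Y$ is a localization of a vector bundle over $Y$. So it is normal, and it is regular if $Y$ is. The components of its special fibre correspond to the components $v$ of $Y_0$ with $\dim c(v)\ge1$, and have multiplicity $e(v)$. By adjunction,
$$\operatorname{ord}_v\eta=-v(\Lambda). \tag{2.6.1}$$

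**2.7 Lemma.** *Let $T$ be a reduced projective $k$-scheme of pure dimension 2, finite over $\mathbb P_k^d$, whose image spans $\mathbb P_k^d$. Assume that its generic hyperplane section $T'$ is connected and has a geometrically integral component. Then the linear forms span a $d$-dimensional subspace of $H^0(T',H)$, and $\deg T\ge d-1$. If $\deg T=d-1$, then $H^1(\mathcal O_{T'})=0$.*

*Proof.* We have $h^0(\mathcal O_T)=h^0(\mathcal O_{T'})=1$. Restricting to $T'$, and then to a hyperplane section $\Gamma$ of $T'$, gives the first two claims. If $\deg T=d-1$, then $H^0(T',nH)\to H^0(\Gamma,nH)$ is onto for all $n\ge1$. So $H^1(\mathcal O_{T'})$ injects into $H^1(T',nH)$, which vanishes for large $n$. ∎

## 3. Integral models of Del Pezzo surfaces of degree $d\ge3$

Here we prove 1.4.1. We choose a maximal lattice and show that it defines an anticanonical model (3.4). We then classify the special fibre (3.6, 3.7) and examine the closed points (3.8).

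**3.1 Definition.** A *witness* for a lattice $\Lambda\subset R_1$ is a valuation $v$ with $e(v)=1$, $v(\Lambda)\ge0$ and $\dim c(v)\ge1$. A lattice is *admissible* if it is $G$-stable and has a witness.

**3.2 Lemma.** *If the reduced image $Z$ of $U(\Lambda)_0$ spans $\mathbb P^d_k$, then the image cycle is $Z$, or $Z$ plus a plane contained in $Z$. Admissible lattices exist.*

*Proof.* The generic section of $Z$ is connected, by Zariski's connectedness theorem. The image cycle has degree $d$, and $\deg Z\ge d-1$ by 2.7. This proves the first claim. Since $d\geq 3$, some component occurs in that cycle with coefficient one.

The field $K$ is $C_1$ by Lang's theorem, so $X_K$ has a rational point [Co, 3.7.1]. Hence a regular model has a component of multiplicity one. Let $\Sigma$ be the orbit of this valuation, and put $\Lambda=R^\Sigma_1$. If $s\in\Lambda$ vanishes on all the centres of $\Sigma$, then $s/t\in\Lambda$. So these centres span $\mathbb P^d_k$, and $U(\Lambda)_0$ has a reduced component. A suitable multiple $t^n\Lambda$ is then admissible. ∎

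**3.3 The maximal lattice.** By 2.3 there is an admissible lattice $\Lambda$ which is maximal under inclusion. Fix one. Put $U=U(\Lambda)$ and $B=B_U$, and let $\tilde B$ be the minimal resolution of $B$.

Let $v$ be a witness. Then $v(\Lambda)=0$, since $t^{-1}\Lambda$ is not admissible. The lattice $R_1^{Gv}\supset\Lambda$ is admissible, so it equals $\Lambda$. Therefore:

$$\text{for every witness }v,\text{ the orbit of }c(v)\text{ spans }\mathbb P^d_k. \tag{3.3.1}$$

**3.4 Proposition.** *The model $U$ is anticanonical and arithmetically Gorenstein, with $H^0(-K_U)=\Lambda$. The surface $B$ has only RDPs, and $\tilde B=B^{\min}$. Every component of $\tilde B_0$ of multiplicity one comes from a witness.*

*Proof.* By (3.3.1) and 3.2, the curve $B_0$ has a smooth point, so 2.5 applies. By (2.6.1), the integer $n$ of 2.5.1 is nonnegative, because there is a witness. The reduced components of $B_0^{\min}$ then come from witnesses with $v(\Lambda)=n$. So $n=0$, and the witnesses correspond exactly to these components.

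Suppose $B$ had a nonrational singularity. By 2.5.2, the centres of all witnesses would meet the generic hyperplane in one and the same $k'$-point. They would all be the same line, against (3.3.1). So $B$ has rational singularities, and $\eta$ generates $H^0(\omega_B)$. Taking residues gives:

(∗) If $T'\subset B_0$ is a reduced curve and $\eta/t\in H^0(\omega_B(T'))$, then $H^1(\mathcal O_{T'})\ne0$.

Put $C=(B_0)_{\rm red}$. If $B_0$ is not reduced, then by 3.2 and 2.7 we have $B_0=C+\lambda$, where $\lambda$ is a line and $H^1(\mathcal O_C)=0$. By (∗), $\eta$ does not vanish along $\lambda$.

Suppose that $\tilde B$ contains a $(-1)$-curve $E$. It is a component of $B_0$ along which $\eta$ vanishes, so it has multiplicity one. It meets only one other component of $\tilde B_0$. Hence the union $T'$ of the other components of $C$ is connected, and contains the centres on $B$ of all components of $B_0^{\min}$. By (3.3.1), the corresponding surface $T\subset U_0$ spans $\mathbb P^d_k$. In particular it does not map into a plane, so by 3.2 we may apply 2.7.

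If $B_0$ is not reduced, then $\deg T\le d-2$, which is impossible. If $B_0$ is reduced, then $\deg T\le d-1$ and $H^1(\mathcal O_{T'})\neq0$ by (∗), which is also impossible. So $\tilde B=B^{\min}$. It follows that $\eta$ trivializes $\omega_B$ and that $B$ has only RDPs.

Since $H^0(\mathcal O_{B_0})=k'$ and $\omega_{B_0}$ is trivial, the ring $\mathcal S=\bigoplus H^0(B_0,nH)$ is Gorenstein with $h$-vector $(1,d-2,1)$. As $d\ge3$, it is generated by $\mathcal S_1$. By 2.7, $\Lambda\otimes k'$ maps onto $\mathcal S_1$.

Let $A=\mathcal O[\Lambda]\otimes k'$, and let $A'$ be its quotient by the largest ideal of finite length. The generic form $s$ is a nonzerodivisor on $A'$, and $A'/s$ surjects onto $\mathcal S$. Hence
$$\dim A_n\ \ge\ \dim A'_n\ \ge\ \sum_{i\le n}\dim\mathcal S_i\ =\ 1+\tfrac12dn(n+1)\ =\ \dim R_n\ \ge\ \dim A_n.$$
So $A=A'$ and $A/s=\mathcal S$, and $\mathcal O[\Lambda]$ is Gorenstein. Its Proj has the normal surface $B$ as generic section. It is therefore regular in codimension one, and equals $U$. All components have $v(\Lambda)=0$, so $H=-K_U$. ∎

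**3.5 Lemma.** *$U$ is cDV at every $G$-fixed closed point. Let $L\subset U_0$ be a $G$-stable line, and suppose some reduced component of $U_0$ is not a plane containing $L$. Then $U$ is regular at the generic point of $L$.*

*Proof.* Let $W\subset\Lambda$ be the lattice of forms whose reductions vanish on the point, or on $L$. Let $s$ be the generic element of $W$, and let $B_s\subset U\otimes\mathcal O'$ be its zero scheme. Then $\operatorname{Res}(1/s)$ trivializes $\omega_{B_s}$. It suffices to show that $B_s$ is normal with only RDPs.

If it is not, $\operatorname{Res}(1/s)$ has a pole on a resolution. Apply 2.6 to $W$. Some reduced component of $U_0$ is not contracted to a point by the projection that $W$ defines. So 2.5.1 applies, with $n\ge1$. A reduced component of the minimal model is then a witness for $t^{-1}W\supsetneq\Lambda$. This contradicts maximality. ∎

**3.6 Lemma.** *Suppose $U_0$ is reduced. Then either $U_0$ is $G$-irreducible and $U$ has isolated singularities, or $U$ has the form (E3), (E4a) or (E4b).*

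*Proof.* Assume that the first alternative fails. All components of $U_0$ are witnesses. The curve $B_0$ is geometrically reduced, with trivial dualizing sheaf. Geometrically, either it has at most one singular point, or it is a nodal cycle of $r\ge2$ rational curves. Indeed, when it is singular the conductor has degree 2 on each normalized component, and a branch with conductor exponent 1 belongs to a node (compare [Sm]).

**3.6.1** *$B_0$ has at most one singular point.* Every union of components of $B_0$ is connected. By (3.3.1) and 2.7, every orbit of components has degree at least $d-1$. So there is only one orbit, and $U$ must be singular along a curve. This curve is a $G$-stable line $\ell$. By 3.5, $U_0$ consists of $d$ planes through $\ell$. The singular point of $B_0$ has embedding dimension $d-1$ and is an RDP of $B$, so $d\le4$.

Let $d=3$ and $\ell=(x=y=0)$. The equation $F$ of $U$ lies in $(t,x,y)^2$. The $G$-stable lattice $\Lambda'=\Lambda+t^{-1}\langle x,y\rangle$ has the balanced equation $F'=t^{-2}F(tx,ty,z,w)$. The reduction $F'_0$ has degree at most 1 in $x,y$. It is nonzero because $B$ has only double points. It has no simple factor, because $\Lambda'$ is not admissible. So we may assume $F'_0=z^3$. Then $x=y=z=0$ is the only triple point of $U$, and it is $G$-fixed. This contradicts 3.5.

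Let $d=4$. Then $U$ is given by $q_i(x,y,z)+tP_i=0$ for $i=1,2$, where the conics $q_1,q_2$ meet in four distinct points. The common zeros of $P_1,P_2$ on $\ell$ are the points of embedding dimension 5. They are finite in number by 3.4, and there cannot be exactly one by 3.5.

Suppose there are two. We may assume $P_1|_\ell=0$ and $P_2|_\ell=uw$, where $u,w$ are the remaining coordinates. Divide $x,y,z$ by $t$, and the two equations by $t^2$ and $t$. The new presentation is balanced, and its special fibre is
$$q_1(x,y,z)+(\text{terms of degree}\le1\text{ in }x,y,z)=uw=0.$$
This is a reduced surface, because $q_1$ is reduced. The larger lattice is thus admissible, a contradiction. So there is no common zero, and we have (E4b).

**3.6.2** *$B_0$ is a cycle.* Let $Z_1,\dots,Z_r$ be the components of $U_0$, and let $D$ be its double curve, of degree $r$. As $H^1(\mathcal O_{U_0})=0$, each $Z_i$ meets the union of the others in a connected set. So $D$ is connected.

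We claim that $r=d$. If there are several orbits, then for each $i$ the components other than $Z_i$ span $\mathbb P^d_k$. By 2.7, $Z_i$ is a plane. If instead $U$ has a singular curve, then $B$ has a point of the form $xy=t^n$ with $n\geq2$. Its exceptional curves have multiplicity one, so $D$ spans $\mathbb P^d_k$ by (3.3.1). Hence $r\ge d$.

Thus $U_0$ is a cycle of $d$ planes, and its double lines $\ell_1,\dots,\ell_d$ span $\mathbb P^d_k$. Consecutive lines meet, so $\ell_1,\dots,\ell_{d-1}$ span at most a hyperplane. The line $\ell_d$ meets this span only once, so $\ell_d\cap\ell_1=\ell_d\cap\ell_{d-1}$. By symmetry all the lines pass through one point $p$, which is $G$-fixed. The embedding dimension of $U_0$ at $p$ is $d$, so $d\le4$ by 3.5.

If $d=3$, no plane is $G$-stable, by (3.3.1). So $U$ is singular along all three lines, and we have (E3).

If $d=4$, write $U$ as $xy=tP$, $zw=tQ$. By 3.5, $P$ and $Q$ do not both vanish at $p$. If $U$ were singular along one double line, it would be singular along all four, by (3.3.1). Then $P$ would vanish on $x=y=z=0$ and $Q$ on $x=z=w=0$, which is impossible. So $U$ has isolated singularities and there are several orbits. Each orbit spans $\mathbb P^4_k$, and we have (E4a). ∎

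**3.7 Lemma.** *If $U_0$ is not reduced, then $U$ has the form (E6).*

*Proof.* Write $U_0=2\Pi+Z_1+\dots+Z_r$ and $B_0=2\lambda+C_1+\dots+C_r$. Recall that $C=(B_0)_{\rm red}$ has arithmetic genus zero. Suppose $C_1$ meets $\lambda$. By (3.3.1) and 2.7, the union of $\Pi$ and the orbit of $Z_1$ has degree $d-1$. So the $Z_i$ form one orbit, and
$$r\deg Z_1=d-2\le7.$$
Each $C_i$ meets $\lambda$ transversally in one point, which comes from a line $\ell_i\subset\Pi$. Away from $\lambda$, the curve $B_0$ is smooth. Let $\rho$ be the number of distinct lines $\ell_i$. The union of the $Z_i$ spans $\mathbb P^d_k$ and has degree $d-2$, so $\rho\ge2$ by 2.7.

On $\tilde B$ we have $\lambda^2=-2$, hence $\lambda\cdot(\tilde B_0-2\lambda)=4$. Let $\mu(c)$ be the contribution of a point $c\in\lambda$ to this number. If $B$ is regular at $c$, then $\mu(c)$ is the number of $C_i$ through $c$. If $B$ is singular at $c$, the exceptional curves over $c$ have multiplicity at least 2 by (3.3.1), so $\mu(c)\ge2$.

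Suppose $\rho=2$, and let $c_1,c_2$ be the two points. If $\mu(c_1)=\mu(c_2)=1$, then $B$ has exactly one singular point, and it is $k'$-rational. It gives a $G$-stable singular line of $U$ not contained in $Z_1$, against 3.5.

So $\mu(c_1)=\mu(c_2)=2$. We claim that at least two of the $C_i$ pass through $c_1$. This is clear if $B$ is regular there. Otherwise $\lambda$ meets an exceptional curve $E_1$ of multiplicity 2, with $\lambda\cdot E_1=1$. Then $E_1^2=-2$. The equation $E_1\cdot\tilde B_0=0$ leaves two options. Either $E_1$ meets one further curve $E_2$ of multiplicity 2 in the same way, or it meets the $C_i$ with total intersection number 2. The chain $E_1,E_2,\dots$ ends with the second option. Since $C_i^2=-2$ forces $C_i\cdot E_j\le1$, the claim follows.

Thus $r\ge4$, so all the $Z_i$ are planes. They all contain the $G$-fixed point where the two lines meet. The embedding dimension there is $d\geq6$, against 3.5.

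So $\rho\ge3$. Each of the $\rho$ points has $\mu=1$. The remaining contribution is at most 1, so it cannot come from a singular point. Hence $B$ is regular, $r=\rho=4$, and $d=6$. If three of the lines were concurrent, all four would be by transitivity, which again contradicts 3.5. ∎

**3.8 Lemma.** *$U$ is cDV at every closed point.*

*Proof.* In case (E3), use 3.5 at the triple point of $U_0$; the other singular points are of type $A$. In case (E4b), the local equation along $\ell$ is $P_2q_1=P_1q_2$. It is of type $A$, since every conic of the pencil is reduced.

In the other cases $U$ has isolated singularities. Suppose it has a point which is not cDV. By 3.5 it has two such points $p_1,p_2$. Let $L$ be the line joining them.

First suppose that every reduced component is a plane containing $L$. Then $U_0$ is reduced, by 3.7. As $B$ is regular, $d=3$ and $U=(f(x,y)+tF=0)$, with $F|_L\ne0$. A simple root of $F|_L$ is of type $A$, and a cubic has at most one multiple root. This is a contradiction.

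Otherwise, a general hyperplane $s_0=0$ through $L$ contains a smooth point of $U_0$. Choose a general $P\in X_K(K)$ reducing to that point. Choose a general lift $s\in\Lambda$ of $s_0$ with $s(P)=0$. The surface $B_s=(s=0)$ has a section and a smooth generic fibre.

We check that $B_s$ is regular at the generic point $\gamma$ of each curve in its special fibre. Note that $U$ is regular at $\gamma$. If $t\notin\mathfrak m_\gamma^2$, a general lift $s$ is not in $\mathfrak m_\gamma^2$. If $t\in\mathfrak m_\gamma^2$, the curve is $L$ or a line in $\Pi$, and $s\notin\mathfrak m_\gamma^2$ because $s_0$ is general.

So $B_s$ is normal and Gorenstein. By 2.5.2 it has at worst an RDP at $p_1$ or at $p_2$, a contradiction. ∎

By (2.4.1), isolated cDV points are terminal. So 3.4 and 3.6–3.8 prove 1.4.1.

## 4. The exceptional models

We first show that an exceptional model excludes a standard one. We then give examples and construct the terminal models.

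**4.1 Proposition.** *Let $U$ be exceptional and $\Lambda=H^0(-K_U)$. If $e(v)=1$, then $R_1^{Gv}\subset\Lambda$.*

*Proof.* Let $j$ be minimal with $t^jR_1^{Gv}\subset\Lambda$. Let $W\neq0$ be the image of this lattice in $\Lambda/t\Lambda$, and let $s$ be a general element of the lattice. Then $v(s)\ge j$. So it suffices to prove that $v(s)\le0$, that is, $v(B_s)\le a(v,U)$.

The space $W$ is $G$-stable, and each orbit of reduced planes spans $\mathbb P^d_k$. Hence $s_0$ vanishes on none of these planes.

Let $\gamma$ be the generic point of the centre of $v$. As $e(v)=1$, we have $t\notin\mathfrak m_\gamma^2$. If $U$ is regular at $\gamma$, then so is $U_0$. In that case $s_0$ is a nonzero linear form on the plane through $\gamma$, and (2.2.2) gives the claim. So assume that $U$ is singular at $\gamma$. By (2.4.1), it suffices to show that $B_s$ has at worst RDPs near $\gamma$.

*Type (E4b).* We have $t\in\mathfrak m^2$ along $\ell$, so there is no such $\gamma$.

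*Type (E6).* The singular points lie on $\Pi$. Since $t\notin\mathfrak m_\gamma^2$ and $U$ is cDV, $U$ is locally a hypersurface $f+tg=0$ in a smooth $\mathcal O$-scheme. Here $f$ vanishes doubly on $\Pi$, and $g(\gamma)=0$. Then $U$ is singular along $\Pi\cap(g=0)$, which is impossible.

*Type (E3).* After a linear change of coordinates the equation is $xyz=t^2f$, with $f\ne0$ at the triple point $p$ of $U_0$. The three double lines form an orbit which spans $\mathbb P^3_k$, so $s_0$ vanishes on none of them. Thus $B_s$ has at worst points of type $A$ away from $p$. If it contains $p$, it has type $D$ there.

*Type (E4a).* At the vertex $t\in\mathfrak m^2$. So we may assume that $\gamma$ is another point of the line $\ell=(x=y=z=0)$. Near $\gamma$ the equation is $xy=tP$, where $P|_\ell\neq0$ vanishes to order at most 2.

If $s_0|_\ell\ne0$, then $B_s$ is at worst of type $A$. Otherwise $W$ vanishes on $\ell$. Some element of $G$ swaps the two planes in both orbits, so $W$ also vanishes on $x=y=w=0$. Hence $s_0=\alpha x+\beta y$, with $\alpha\beta\ne0$. Then $B_s$ has an equation $x^2=tP'$, where $P'|_\ell$ has order 1 or 2. This is of type $A$ or $D$. ∎

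**4.2 Proof of 1.4.2.** Let $U$ be exceptional, and let $U'$ be standard or exceptional, with lattice $\Lambda'$. The fibre $U'_0$ has a reduced component, so $\Lambda'\subset\Lambda$ by 4.1. If $U'$ is exceptional, symmetry gives $U'=U$.

If $U'$ is standard, then by (2.2.1) every crepant valuation of $U$ has $a(v,U')\le0$. Each of them is therefore a component of $U'_0$. But in all four types $U$ has at least two orbits of crepant valuations. ∎

**4.3 Proof of 1.4.3.** Here we work over the original ring. The sizes of the orbits show that the stated extensions are necessary. Conversely, lift such an extension to an unramified extension of $\mathcal O$.

* For (E3), take $N(x,y,z)=t^2w^3$, where $N$ is the cubic norm form.
* For (E4a), take $N(x,y)=tu^2$ and $N(z,w)=tu^2$, where $N$ is the quadratic norm form.
* For (E4b), take the pencil of conics through a point $(1:\theta:\theta^2)$ of degree 4, with $P_1=u^2$ and $P_2=w^2$.

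In each case, perturb the equations modulo a high power of $t$ to make $X_K$ smooth.

For (E6), let $l_1,\dots,l_4$ be the conjugates of the generic element of trace zero in the quartic extension. Resolve the six nodes of the double plane $w^2=tl_1l_2l_3l_4$, and contract the four ramification curves. The result is a sextic Del Pezzo surface. Its anticanonical sections are spanned by the $l_i$ and the $a_i=w/l_i$, which satisfy
$$a_il_i=a_jl_j,\qquad a_ia_j=t\,l_ml_n\qquad(\{i,j,m,n\}=\{1,2,3,4\}).$$
Modulo $t$, the ring with these relations is spanned by $k[l]$, $wk[l]$ and the four spaces $a_ik[a_i,l]/(l_i)$. Its Hilbert series is thus at most $(1+4T+T^2)/(1-T)^3$. So the relations define the flat closure $U$.

Its fibre is $2\Pi+\sum Z_i$, where $\Pi=(a_1=\dots=a_4=0)$ and $Z_i=(l_i=0,\ a_j=0\text{ for }j\ne i)$. Away from $\Pi$, the model is smooth. Where $l_3l_4\ne0$, it is the hypersurface $a_1l_1=a_2l_2$, with $t=a_1a_2/(l_3l_4)$. So $U$ has only nodes. By symmetry, $K_U+H$ is linearly equivalent to a multiple of $\Pi$. That multiple is zero, because $\Pi$ is not $\mathbb Q$-Cartier at the nodes. ∎

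This completes the proofs of 1.4 and 1.5.

**4.4 Proof of 1.6 for $d\ge3$.** We may assume that the model $U$ of §3 is exceptional. Its crepant valuations are its components and one valuation over each singular line, since these lines are generically of type $A_1$. In each type they form two orbits, $\Sigma$ and $\Sigma'$.

We form $A$ by adjoining elements of $R_2$ to $\mathcal O[\Lambda]$. We will arrange that $\Sigma$ is the set of components of $U(A)_0$ and that $v(A)<0$ on $\Sigma'$. In each case the locus where $\Lambda$ vanishes on $\operatorname{Proj}A$ is finite, so $v(A)=v(\Lambda)=0$ on $\Sigma$. By (2.2.1),
$$a(v,U(A))=-v(A)\ge-v(\Lambda)\geq 0,$$
with strict positivity outside $\Sigma$. So $U(A)$ is terminal, of index at most 2.

*Type (E3).* Write $xyz=t^2f$ and adjoin $\alpha=yz/t$, $\beta=zx/t$ and $\gamma=xy/t$. The special fibre lies over the three double lines. Over a point with $x=y=0$ and $z\ne0$, it is given by $\gamma=0$ and $\alpha\beta=zf$. Over the triple point it lies in $\alpha\beta=\beta\gamma=\gamma\alpha=0$. So its components are the three divisors over the lines, and they have $e=1$. On the plane $x=0$ we have $v(\alpha)=-1$.

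*Type (E4a).* Adjoin $\alpha=xw/t$ and $\beta=yz/t$. The special fibre lies over $(x=z=0)\cup(y=w=0)$. We have
$$y\alpha=wP,\qquad w\beta=yQ,\qquad\alpha\beta=PQ. \tag{4.4.1}$$
Over the plane $x=z=0$, the map is an isomorphism where $yw\ne0$. Its image meets $yw=0$ in a finite set, since $P$ and $Q$ do not vanish identically on the respective lines. The fibres over this set have dimension at most 1. The other plane is symmetric. So these two planes are the components. On the other two planes, $\alpha$ or $\beta$ has a pole.

*Type (E4b).* Adjoin $m/t$ for all quadratic monomials $m$ in $x,y,z$. The special fibre lies over $\ell$. Over a point of $\ell$ it is, as a set, the conic $P_2q_1=P_1q_2$ minus the four base points. So its only component is the exceptional divisor over $\ell$, which has $e=2$. The planes have $v(A)<0$.

*Type (E6).* Let $Z=(U_0)_{\rm red}$. By duality, the ideal of $Z$ in $U_0$ is $\omega_\Pi(1)=\mathcal O_\Pi(-2)$. So the ideal of $Z$ in $U$ is generated by $t$ and one quadric $q$. Adjoin $q/t$. Away from one point this gives a chart of the blow-up of $Z$. That blow-up is an isomorphism off the isolated singular points, and its fibres have dimension at most 1. The element $q/t$ has a pole along $\Pi$ and none along the $Z_i$. So the components are the $Z_i$.

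This proves the table for $d\geq3$.

Finally, let $U$ be of type (E4b). Suppose $X$ is a terminal model with ample $-K_X$, whose fibre is one orbit $Gv$ with $e(v)=1$. If $v$ were a plane of $U_0$, then $X=\operatorname{Proj}R^{Gv}=U$, which is not terminal. So $v$ is exceptional over $U$, and its centre is a smooth point or curve of $U_0$ generically off $\ell$.

Take a general $s\in H^0(X,-mK_X)$, with $-mK_X$ very ample. As $X$ is terminal, $s$ has the same order $n<0$ along all four planes. So $s/t^n$ is a section of $\mathcal O_U(m)$ which cuts a curve of degree $m$ on each plane. By (2.2.2), $v(s)\le n<0$. This is a contradiction. ∎

## 5. Del Pezzo surfaces of degree 2

We now prove 1.6 for $d=2$. We start from a maximal double plane (5.2) and enlarge its anticanonical algebra until one orbit of crepant valuations is left. The operations in 5.3 extend those of [Co, §4] and [AFK].

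**5.1 The maximal equation.** For a lattice $\Lambda\subset R_1$, the algebra of $U(\Lambda)$ over $\mathbb P^2_{\mathcal O}$ is reflexive of rank 2. Off a finite set it is an extension of $\mathcal O(-2)$ by $\mathcal O$, and this extension splits. So $U(\Lambda)$ is a hypersurface
$$w^2+Q(x,y,z)\,w=F(x,y,z)$$
in $\mathbb P(1,1,1,2)$. After scaling $\Lambda$, this equation is balanced.

By 2.3 we may take $\Lambda$ maximal among the $G$-stable lattices with $v(\Lambda)\ge0$ on the components of $U(\Lambda)_0$. Put $U=U(\Lambda)$; then $v(\Lambda)=0$ on its components. Maximality has two consequences.

*5.1.1 $U$ is regular over the generic point of every $G$-stable line $x=0$.* Otherwise, after adding a quadric to $w$, the equation lies in $(t,x,w)^2$. We could then divide $x$ and $w$ by $t$.

*5.1.2 Over a $G$-fixed point $x=y=0$, the equation cannot have order $\ge4$ for the weights $(2,1,1,1)$ on $(w,t,x,y)$.* Otherwise we could divide $x,y$ by $t$ and $w$ by $t^2$.

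If $U_0$ is integral, its normalization has algebra $\mathcal O\oplus\mathcal O(-j)$ with $j\ge1$. So its nonnormal locus lies over at most one line. By 5.1.1, $U$ then has isolated singularities.

If $U_0$ is a double plane, we write the equation as $w^2+tQ'w=tF'$. By 5.1.1, the quartic $F'_0$ contains no $G$-stable line. So it is reduced, or it is the square of a reduced conic.

**5.2 Lemma.** *$U$ is cDV except at possibly one point $p$, which we call special. At a special point, $U_0$ is a double plane. For the weights $(3,2,1,1)$ on $(w,t,x,y)$, the leading form of the equation there is*
$$w^2+t\,l(x,y)\,w=t^3+t^2q_2(x,y)+t\,q_4(x,y), \tag{5.2.1}$$
*where $q_4$ has four distinct roots or equals $x^2y^2$.*

*Proof.* Consider a point which is not cDV, over $x=y=0$. Apply Lipman's list to a generic section through it. After adding a quadric to $w$, one of two things holds:

(i) the equation has order $\ge4$ for the weights in 5.1.2;

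(ii) its cubic term is $\lambda^3$, for a nonzero linear form $\lambda$ in $t,x,y$, and it has order 6 when $w$, $\lambda$ and the other two parameters have weights $3,2,1,1$.

Suppose $U_0$ is a double plane. If $F'_0$ has multiplicity at most 2 at the point, the point is regular or of type $A$ or $D$. There is at most one point of higher multiplicity, and it is $G$-fixed. So (ii) holds, by 5.1.2. The cubic term is divisible by $t$, so $\lambda=t$. After rescaling we get (5.2.1), with $q_4=F'_0$.

Suppose $U_0$ is reduced. In case (ii) we may then take $\lambda=x$. Since $\deg Q=2$ and $\deg F=4$, the equation lies in $(t,x,w)^2$. The term $x^3$ makes $U_0$ integral. This contradicts 5.1.

In case (i) there are two such points, by 5.1.2. So $U_0$ is a cone with two vertices, and has the form $w(w+x^2)=0$. Write $U$ as $w(w+Q)=tF'$. By 5.1.1, $F'_0$ is nonzero on the line $x=0$. It must vanish there to order at least 3 at both points, which is impossible for a quartic. ∎

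**5.3 Proof of 1.6 when there is no special point.** Now $U$ is canonical. Its crepant valuations are finite in number, and their centres in $\mathbb P^2_k$ have positive dimension. Let $A\supset\Lambda$ have a balanced presentation with flat Proj. Since $v(A)\le v(\Lambda)\le0$, the scheme $\operatorname{Proj}A$ is normal and canonical, by 2.2. Every valuation crepant for it is crepant for $U$. Hence:

*5.3.1 $\operatorname{Proj}A$ has no singular curve over a closed point of $\mathbb P^2_k$. It is terminal if it is regular at all points lying over nonclosed points of $\mathbb P^2_k$.*

Three cases are immediate.

* If $U$ has isolated singularities and $U_0$ is reduced and $G$-irreducible, take $X=U$.
* Suppose $U=(w(w+Q)=tF')$ has isolated singularities and $G$ preserves each plane. Adjoin $u=w/t$. The new fibre $Q_0u=F'_0$ is integral, and $u$ has a pole along the other plane. So the new model is terminal.
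* Suppose $U_0$ is a double plane and $F'_0$ is reduced and $G$-irreducible. Adjoin $u=w/t$. The new fibre is the cone $F'_0=0$, and 5.3.1 applies.

In every other case, 5.1.1 shows that the equation lies in $(t,w,S)^2$, where $S_0$ is a reduced, $G$-irreducible conic. Here $S=Q$ in the case of two planes, and $S_0$ divides $F'_0$ in the case of a double plane. Adjoining $w/t$ and $S/t$ gives a $G$-stable algebra $A=\mathcal O[x,y,z,a,b]$. It has a balanced presentation
$$S=t\Theta,\qquad\Phi=0\qquad\text{in }\mathbb P(1,1,1,2,2), \tag{5.3.2}$$
with $\deg\Theta=2$ and $\deg\Phi=4$.

Any $G$-stable balanced presentation of this form is flat. Indeed, if $\Phi_0$ vanished over one component of $S_0$, it would vanish over all of them. Dividing $\Phi$ by $t$ would then produce a valuation with $v(\Lambda)>0$.

Each such algebra lies in $R^{\{v\}}$ for one of the finitely many crepant $v$. So we may choose one with $A_2$ maximal. Put $Y=\operatorname{Proj}A$.

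The quadratic part $N(a,b)$ of $\Phi_0$ is nonzero. Otherwise $Y_0$ would contain the curve $x=y=z=0$, along which $-K_Y=\mathcal O(1)$ is not Cartier. But canonical singularities are Gorenstein in codimension two. So every component of $Y_0$ dominates a component of $S_0$, and we may assume $N=ab$ or $N=a^2$.

Suppose $\Phi_0$ is irreducible over the function fields of the components of $S_0$. Then the affine conics it defines over these fields are regular. By 5.3.1, we can take $X=Y$.

Otherwise, modulo the first equation,
$$\Phi=\ell_1\ell_2-t\Psi.$$
Here either $(\ell_1,\ell_2)=(a,b)$ after a translation, or $\ell_i=a-r_i(x,y,z)$. In the second case the roots $r_i$ are polynomial on each component of $S_0$, by normality. If $S_0$ is a line pair, we order the roots so that they agree at its node.

In the first case, suppose $Y$ is singular along a component of $a=b=0$. By symmetry it is singular along all of them, so $\Phi\in(t,a,b)^2$. We could then divide $a$ and $b$ by $t$, against maximality.

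In either case, $(\ell_1=0)\subset Y_0$ is not $G$-stable for any such factorization. Otherwise we could divide $\ell_1$ and $\Phi$ by $t$.

It follows that $Y_0$ is reduced and that $Y$ is regular over the generic points of $S_0$. So $Y$ is terminal. If $Y_0$ is $G$-irreducible, take $X=Y$.

In the remaining case we may assume that $S=xy$ and that one orbit is
$$\Sigma=(x=\ell_1=0)\cup(y=\ell_2=0).$$
If $\ell_i=a-r_i$, then $r_1\ne r_2$ at the node, since otherwise reordering the roots would make $(\ell_1=0)$ stable. So $x=y=\ell_1=\ell_2=0$ is a single point. As $Y$ has isolated singularities, $\Theta$ vanishes on no curve of $Y_0$ in $x=y=0$. Likewise $\Psi$ vanishes on no curve of $Y_0$ in $\ell_1=\ell_2=0$.

Adjoin $\alpha=x\ell_2/t$ and $\beta=y\ell_1/t$, which have degree 3. Repeat the computation (4.4.1), with $(\ell_1,\ell_2,\Theta,\Psi)$ in place of $(z,w,P,Q)$. It shows that the new fibre has components $\Sigma$, and that $\alpha$ or $\beta$ has a pole along each of the other two components. So the new model is terminal. Its algebra is generated in degrees 1, 2 and 3, so its index divides 6. ∎

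**5.4 Proof of 1.6 when there is a special point.** Let $\tilde U\to U$ be the weighted blow-up with weights $(3,2,1,1)$. Its exceptional divisor $E$ is the integral sextic (5.2.1). It is crepant and Cartier, and $e(E)=2$.

*5.4.1 Either $E$ has only RDPs, or it is $w^2=t(t+xy)^2$. In both cases $\tilde U$ is cDV along $E$.*

Suppose first that $E$ is normal. A normal Gorenstein Del Pezzo surface either has only RDPs, or is a cone over an elliptic curve [HW]. On such a cone, the rational curve $t=w=0$ would pass through the vertex. But $q_4$ has no triple root, so the singular points on that curve are of type $A$ or $D$.

Now suppose that $E$ has a singular curve. It dominates the line with coordinates $(x:y)$, and it is not contained in $t=0$. If $\operatorname{char}k\ne2$, completing the square gives the stated form.

If $\operatorname{char}k=2$, then $l=0$, and along the curve we have $t^2=q_4$ and $dq_4+t\,dq_2=0$. If $dq_2\neq0$, then $t$ is a rational function of $x,y$ there. So $q_4$ is a square, $dq_4=0$ and $t=0$, a contradiction. Hence $q_2$ and $q_4$ are both squares, which again gives the stated form.

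This nonnormal surface has only normal crossings and pinch points. So $\tilde U$ has at worst points of type $A$ or $D$ along it. This proves 5.4.1.

Thus $U$ is canonical. A crepant valuation over $p$ is either $E$ or is centred on the double curve of $E$.

Let $\tau^2=t$. Call the elements of $R$ *even* and those of $\tau R$ *odd*; this makes sense in every characteristic. Put $x'=x/\tau$, $y'=y/\tau$ and $w'=w/\tau^3$. Let $A$ be the even part of $\mathcal O[\tau][x',y',z,w']$.

The chart $z\ne0$ of $\operatorname{Proj}A$ is the $t$-chart of $\tilde U$, and $E$ is the only component of the special fibre. The elements $x'^2,y'^2,z^2$ have no common zero. Every crepant valuation not centred at $p$ has $v(A)<0$. So $X=U(A)$ is the required model, unless $\tilde U$ is singular along the double curve of $E$.

In that last case put $S=z^2+x'y'$. The equation reduces to $w'^2=S^2$ and lies in $(\tau,w',S)^2$. Adjoin $a=w'/\tau$ and $b=S/\tau$, and let $A$ again denote the even part. The elements $a,b$ have opposite parities and satisfy
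$$S=\tau\Theta,\qquad\Phi=0,\qquad\Phi\equiv a^2-b^2+(\text{terms of degree}\le1\text{ in }a,b)\pmod\tau. \tag{5.4.2}$$

Let $\kappa$ be the field of even rational functions on the conic $S=0$. Put $u=x'/z$. Over the generic point of the conic, $\tau u$ is an even parameter. The locus where it vanishes is an affine conic over $\kappa$, whose quadratic part is similar to $\xi^2-u^2\zeta^2$. As $u^2$ is not a square in $\kappa$, this conic is integral. It is an open part of the exceptional curve of the blow-up of an RDP. So $U(A)_0$ has one component, which is crepant and has $e=2$.

Suppose $U(A)$ is singular at a point of this affine conic. A nonregular point of an integral conic is rational. So over the generic point of $S=0$ we have
$$\Phi\equiv(a-\alpha)^2-(b-\beta)^2,$$
where $\alpha,\beta$ have the parities of $a,b$. Setting $b=0$ shows that $\alpha+\beta$ is integral over $k[x',y',z]/(S)$. Hence it is a quadratic form, and so are its even and odd parts. After translating $a$ and $b$, we have $\Phi\in(\tau,a,b)^2$ modulo the first equation. Divide $a,b$ by $\tau$ and $\Phi$ by $\tau^2$. This returns us to (5.4.2).

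Each such step blows up an RDP over the generic point of the conic, so the process stops. At that stage $U(A)$ is regular over this generic point. Every crepant $v$ with $v(A)=0$ has its centre there, so $U(A)$ is terminal. The elements $x'^2,y'^2,z^2$ and the even one of $a,b$ have no common zero. So the index is at most 2. ∎

**5.5 Example.** Let $q(x,y)$ be a quartic form over $\mathbb Z_p$ which is irreducible modulo $p$. Consider the balanced model
$$Y=\bigl(tu^2=q(x,y)+t^2z^4\bigr)\subset\mathbb P(1,1,1,2).$$
Its fibre is one orbit of four copies of $\mathbb P(1,1,2)$. It is not terminal, because the weights $(1,1,1,2)$ on $(x,y,u,t)$ give a crepant exceptional divisor.

Comparing orders in the equation shows that no valuation with $e=1$ is centred in $x=y=0$. Elsewhere $Y_0$ is smooth. At a smooth point of $\mathbb P(1,1,2)$, a curve of degree $m$ has multiplicity at most $m$. So the argument at the end of 4.4 applies. The generic fibre has no terminal model with ample $-K$ and an integral special fibre. This completes the proof of 1.6.
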